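\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CY}{\mathrm{CY}}

\numberwithin{equation}{section}

\begin{document}

\title[Calabi-Yau metrics at an arbitrary nef class]{Gromov-Hausdorff limits of Calabi-Yau metrics at an arbitrary nef class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Ricci-flat K\"ahler metrics on a compact Calabi-Yau manifold whose classes approach an arbitrary nef class from pseudoeffective directions. We prove that convergence as currents implies Gromov-Hausdorff convergence, and we construct the limit space from the limit current. As a measure space the limit is a quotient of the manifold that depends only on the class. Its dimension also depends only on the class and is at most twice the numerical dimension, and it is a point exactly when the class contains a single closed positive current. On projective manifolds that satisfy the cone and abundance conjectures we prove that the metrics do converge, at every real nef divisor class, and that the limit space is the base of a fibration.
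\end{abstract}

\maketitle

\section{Introduction}
By Yau's theorem \cite{yau}, each K\"ahler class on a compact K\"ahler manifold with vanishing real first Chern class contains exactly one Ricci-flat K\"ahler metric. These metrics degenerate at the boundary of the K\"ahler cone. The degeneration is now well understood when the boundary class is pulled back by a holomorphic map, because the map tells us what the limit should be. Many boundary classes do not come from any map, and for these very little is known beyond tori and $K3$ surfaces. In this paper we describe the limit spaces for all boundary classes, in all dimensions.

Let $X$ be a compact Calabi-Yau manifold of complex dimension $n$, and write $\CY(\kappa)$ for the Ricci-flat metric in a K\"ahler class $\kappa$. The probability measure
$$\mu=\frac{\CY(\kappa)^n}{\kappa^n}$$
does not depend on $\kappa$. Let $\alpha\in H^{1,1}(X,\R)$ be nef, and let $\PP(\alpha)$ be the set of closed positive $(1,1)$-currents in $\alpha$. The class is \emph{rigid} if $\PP(\alpha)$ has one element. Its numerical dimension $\nu(\alpha)$ is the largest $p$ with $\alpha^p\neq0$. Take K\"ahler classes $\alpha_i\to\alpha$ and put $\omega_i=\CY(\alpha_i)$. The following problem, which goes back to Yau, McMullen and Wilson, is the subject of Tosatti's paper \cite{to09}.\\

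\noindent{\bf Question:}\ \emph{Do the $\omega_i$ converge, as currents and as metric spaces, and what are the limits?}\\

When $\alpha^n>0$ the answer was given in \cite{to09}, and completed in \cite{rz,song,ct}. When $\alpha$ is pulled back by a fibration and $\alpha_i=\alpha+t_i\kappa$, the metrics collapse to a canonical metric on the base \cite{gw,to10,ht,stz,sz}. For other classes smooth convergence outside a subvariety can fail \cite{ft18}, and the limit can be a point \cite{ft23} or an interval \cite{fo}. Weak convergence along a segment $\alpha+t\kappa$ is posed as an open problem in \cite[Question 3.2]{to25}.

Limits along sequences that are tangent to the boundary can differ from limits along segments (see \cite{ft23} and section \ref{examples}), so some restriction on the sequence is needed.

\begin{defn}
A sequence of K\"ahler classes $\alpha_i\to\alpha$ \emph{dominates} $\alpha$ if $\alpha_i-\lambda_i\alpha$ is pseudoeffective for some numbers $\lambda_i\to1$.
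\end{defn}

This covers every sequence $\alpha+\kappa_i$ with $\kappa_i\to0$ K\"ahler, and every sequence at all when $\alpha^n>0$. To a closed positive current $T$ we attach the set of real functions
$$\LL(T)=\{u\in W^{1,2}(X)\ |\ 2\sqrt{-1}\de u\wedge\db u\leq T\}.$$
If $T$ is a K\"ahler metric, these are its $1$-Lipschitz functions. Our main result says that they remain the $1$-Lipschitz functions in the limit, however singular $T$ is and however much $X$ collapses.

\begin{thm}\label{main1}
Let $X$ be a compact Calabi-Yau manifold, let $\alpha$ be any nef class, and let $\alpha_i$ dominate $\alpha$. Suppose that $\omega_i\to T$ as currents, which always holds along a subsequence. Then $(X,\omega_i,\mu)$ converges in the measured Gromov-Hausdorff sense to a compact metric measure space $(Y_T,d,m)$ that depends only on $T$. It is characterized by the existence of a measurable map $\pi:X\to Y_T$ with $\pi_*\mu=m$ and
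\begin{equation}\label{real}
\LL(T)=\{f\circ\pi\ |\ f:Y_T\to\R\textrm{ is $1$-Lipschitz}\}.
\end{equation}
Moreover $d_{\omega_i}(x,x')\to d(\pi(x),\pi(x'))$ in $L^1(X\times X)$.
\end{thm}

The map $\pi$ is a measurable substitute for the Iitaka fibration of $\alpha$. The Iitaka fibration of a line bundle is defined by ratios of sections. Their analogues here are the functions $\psi\in L^1(\mu)$ such that $\ddb\psi=T'-T''$ for some $T',T''\in\PP(\alpha)$. Let $\HH_\alpha\subset L^1(\mu)$ be their closed linear span. By the dimension of a limit space we mean the dimension of its tangent cone at almost every point.

\begin{thm}\label{main2}
In the setting of Theorem \ref{main1}:
\begin{itemize}
\item[(a)] $\pi^*L^1(Y_T,m)=\HH_\alpha$. So the quotient $\pi:(X,\mu)\to(Y_T,m)$ depends, up to null sets, only on $\alpha$.
\item[(b)] The dimension $k(\alpha)$ of $Y_T$ depends only on $\alpha$, and $k(\alpha)\leq2\nu(\alpha)$.
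\item[(c)] Along any sequence of K\"ahler classes that tends to $\alpha$, dominating or not, all Gromov-Hausdorff limits of the Ricci-flat metrics have dimension at most $k(\alpha)$.
\end{itemize}
\end{thm}

\begin{cor}\label{rigid}
For a nef class $\alpha$ on a compact Calabi-Yau manifold the following are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is rigid;
\item[(ii)] $\diam(X,\CY(\alpha_i))\to0$ for every sequence of K\"ahler classes $\alpha_i\to\alpha$;
\item[(iii)] $\diam(X,\CY(\alpha_i))\to0$ for one sequence that dominates $\alpha$.
\end{itemize}
\end{cor}

Fu and Ouyang \cite{fo} recently found this equivalence on $K3$ surfaces, and they proved (iii)$\Rightarrow$(i) in all dimensions for sequences $\alpha+\kappa_i$ with $\kappa_i$ K\"ahler.

We then turn to the original setting of \cite{to09}, where $X$ is projective and the classes lie in the real N\'eron-Severi space $N^1(X)_\R$. This is no restriction if $h^{2,0}(X)=0$, for example if the holonomy is $SU(n)$ with $n\geq3$. Consider the following condition.

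\begin{itemize}
\item[(H)] There are semiample line bundles $L_1,\dots,L_r$ such that every class in the ample cone has the form $\gamma^*(\sum_ja_jL_j)$ with $a_j\geq0$ and $\gamma\in\Aut(X)$.
\end{itemize}

The Morrison-Kawamata cone conjecture \cite{mor,kaw} and the log abundance conjecture together predict that (H) always holds. Known cases are listed in section \ref{examples}. A class is called \emph{semiample} if it is a nonnegative real combination of semiample line bundles. Such a class $b$ defines a contraction $X\to B$, a canonical K\"ahler metric $\omega_b$ on a Zariski open set $B^\circ\subset B$, and a current $T_b\in\PP(b)$, the pullback of $\omega_b$ (see section \ref{facts}).

\begin{thm}\label{main3}
Let $X$ be a projective Calabi-Yau manifold that satisfies {\rm (H)}, and let $\alpha\in N^1(X)_\R$ be nef.
\begin{itemize}
\item[(a)] There are a unique semiample class $b$ and a unique closed positive current $R$ with $\PP(\alpha)=R+\PP(b)$. The class $\alpha-b$ is nef and rigid, and $0$ lies in the closure of its $\Aut(X)$-orbit.
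\item[(b)] For every sequence in the ample cone that dominates $\alpha$, the metrics $\omega_i$ converge as currents to $R+T_b$, and $(X,\omega_i)$ converges in the Gromov-Hausdorff sense to the metric completion of $(B^\circ,\omega_b)$.
\item[(c)] Every Gromov-Hausdorff limit of Ricci-flat K\"ahler metrics of diameter one on $X$, with classes anywhere in the ample cone, is such a completion for some semiample class.
\end{itemize}
\end{thm}

Theorems \ref{main1} and \ref{main2} and Corollary \ref{rigid} are unconditional. We do not prove weak convergence of the whole sequence without (H). In that generality our results reduce the metric half of the Question to the half about currents, and show that the measure space and the dimension of the limit are unique.

Section \ref{facts} collects the known results that we use. In section \ref{prelim} we construct the map $\pi$ and discuss earlier work. Theorems \ref{main1} and \ref{main2} are proved in section \ref{limits}, and Theorem \ref{main3} in section \ref{proj}. Section \ref{examples} contains examples and section \ref{direc} some open problems.

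\section{Some facts from Riemannian and complex geometry}\label{facts}
We fix a Ricci-flat K\"ahler metric $\omega_0$, with ample class if $X$ is projective. All $L^p$ norms refer to $\mu$. Automorphisms of $X$ preserve $\mu$, because they pull back Ricci-flat metrics to Ricci-flat metrics. For a real function $u$ we write
$$Q(u)=2\sqrt{-1}\de u\wedge\db u,\qquad\textrm{so that}\quad Q(u)(\xi,J\xi)=du(\xi)^2+du(J\xi)^2.$$
For a K\"ahler metric $\omega$ we have $|\nabla u|^2=\mathrm{tr}_\omega Q(u)$ and $\Delta u=2\,\mathrm{tr}_\omega\ddb u$, and $|\nabla u|\leq1$ is equivalent to $Q(u)\leq\omega$.

Let $\omega$ be Ricci-flat. If $u\in\LL(S)$ and $[\omega]-[S]$ is pseudoeffective, then
\begin{equation}\label{energy}
\int_X|\nabla u|_\omega^2\,d\mu\leq n\frac{[S]\cdot[\omega]^{n-1}}{[\omega]^n}\leq n.
\end{equation}
If $\omega+\ddb\psi\geq0$, then $(\Delta\psi+2n)\mu$ is a positive measure of mass $2n$, so $(\Delta\psi)\mu$ has total variation at most $4n$. If in addition $\psi\geq0$, then smoothing by the heat flow and integrating by parts gives
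\begin{equation}\label{psh}
\int_X|\nabla\psi|^2_\omega\,d\mu\leq2n\int_X\psi\,d\mu.
\end{equation}
The Green operator of $\omega_0$ is compact from measures to $L^1$, and this has the following standard consequence.

\begin{lem}\label{pot}
Let $S_i$ and $S_i'=S_i+\ddb\psi_i$ be closed positive currents with $\int_X\psi_i\,d\mu=0$. If $S_i\to S$ and $S_i'\to S'$ weakly, then $\psi_i$ converges in $L^1$ to a function $\psi$ with $S'=S+\ddb\psi$.
\end{lem}

By \cite[Theorem 3.1]{to09}, Ricci-flat metrics whose classes stay in a bounded set have diameter at most some $D$. They therefore satisfy uniform volume doubling and Poincar\'e inequalities. They also satisfy the estimates in the next lemma, where $P_s=e^{s\Delta}$ and the constants $C_s$ depend only on $n,D$ and $s>0$.

\begin{lem}\label{heat}
Let $\omega$ be a Ricci-flat K\"ahler metric on $X$ with diameter at most $D$.
\begin{itemize}
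\item[(a)] $\|P_su-u\|_{L^2}^2\leq s\|\nabla u\|^2_{L^2}$, and $\|P_su-u\|_{L^1}$ is at most $s$ times the total variation of $(\Delta u)\mu$.
\item[(b)] For each unit vector $e\in T_xX$ there is a smooth vector field $\xi$ such that $d(P_su)(e)=\int_Xdu(\xi)\,d\mu$ for all $u\in W^{1,2}(X)$, and
$$\|\xi\|_{L^1}\leq1,\qquad\|\xi\|_{L^\infty}+\|\nabla\xi\|_{L^2}\leq C_s.$$
\item[(c)] $\|P_su\|_{L^\infty}+\|\nabla P_su\|_{L^\infty}\leq C_s\|u\|_{L^1}$.
\item[(d)] For each $\Lambda>0$, a function $u\in W^{1,2}(X)$ agrees with a $\Lambda$-Lipschitz function outside a set of measure at most $C(n)\Lambda^{-2}\|\nabla u\|^2_{L^2}$.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) follows from the spectral theorem and from $P_su-u=\int_0^sP_\tau\Delta u\,d\tau$. Let $p_s$ be the heat kernel with respect to $\mu$. The estimates of Li-Yau \cite{ly} and Bishop-Gromov give $p_s\leq C_s$.

For (b), recall that $d$ intertwines $P_s$ with the Hodge heat flow on $1$-forms. Let $\xi=\xi_s$ be the kernel of that flow at $x$, contracted with $e$. Since $\mathrm{Ric}=0$, the Hodge Laplacian on $1$-forms is $\nabla^*\nabla$, and Kato's inequality gives $|\xi_s|\leq p_s(x,\cdot)$ \cite{hsu}. This proves the $L^1$ and $L^\infty$ bounds. Since $\xi_s=e^{-\frac s2\nabla^*\nabla}\xi_{s/2}$, the spectral theorem gives $\|\nabla\xi_s\|^2_{L^2}\leq s^{-1}\|\xi_{s/2}\|_{L^2}^2\leq C_s$.

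For (c), apply $P_{s/3}$ three times. It maps $L^1$ to $L^\infty$, it maps $L^2$ to $W^{1,2}$, and by (b) it maps $W^{1,2}$ to Lipschitz functions. Part (d) is the usual Lipschitz truncation by the maximal function of $|\nabla u|$, which needs only the doubling and Poincar\'e inequalities \cite{hk}.
\end{proof}

Now let $\omega_i$ be Ricci-flat with bounded diameters. Along a subsequence, $(X,\omega_i,\mu)$ converges to a compact metric measure space $(Y,d,m)$, and $m$ has full support. This means that there are Borel maps $F_i:X\to Y$ with $\ve_i$-dense image that distort distances by at most $\ve_i\to0$, and such that $(F_i)_*\mu\to m$ weakly. We will use the following structure theorem.

\begin{thm}[Cheeger-Colding \cite{cc96,cc3}, Colding-Naber \cite{cn}]\label{cc}
There is an integer $k$, the dimension of $Y$, such that the tangent cone at $m$-almost every point is $\R^k$. Moreover:
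\begin{itemize}
\item[(a)] Up to an $m$-null set, $Y$ is a countable union of Borel sets that are bi-Lipschitz to subsets of $\R^k$, by charts that send $m$ to absolutely continuous measures.
\item[(b)] If $k\geq1$, there are $c,C>0$ and, for large $i$, smooth functions $f_{1,i},\dots,f_{k,i}$ on $X$ with $|f_{a,i}|+|\nabla f_{a,i}|+|\Delta f_{a,i}|\leq C$, such that the matrix $(\langle\nabla f_{a,i},\nabla f_{a',i}\rangle)$ is at least $\frac12\mathrm{Id}$ on a set of $\mu$-measure at least $c$. Here the norms and the Laplacian are those of $\omega_i$.
\end{itemize}
\end{thm}
The functions in (b) are the harmonic almost splitting functions of \cite{cc96} on a small ball around a regular point, multiplied by the cutoff function of the same paper.

Finally suppose that $X$ is projective. A semiample class $b$ is the pullback of a real ample class $\beta$ under a unique morphism $\Phi:X\to B$ with connected fibers onto a normal projective variety. Let $\ell=\dim B$ and let $\omega_B\in\beta$ be a K\"ahler form.

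\begin{thm}[Eyssidieux-Guedj-Zeriahi \cite{egz}, Song-Tian \cite{st}; see also \cite{to10}]
There is a unique closed positive current $\omega_b=\omega_B+\ddb\varphi_b$ on $B$ with $\varphi_b$ bounded and $\omega_b^\ell=(\beta^\ell)\,\Phi_*\mu$. It is a smooth K\"ahler metric on a nonempty smooth Zariski open set $B^\circ$ over which $\Phi$ is a submersion.
\end{thm}
We put $T_b=\Phi^*\omega_b$. If $b=0$ then $B$ is a point and $T_b=0$. By uniqueness, $\gamma^*T_b=T_{\gamma^*b}$ for all $\gamma\in\Aut(X)$. We also need the reverse Khovanskii-Teissier inequality \cite{lx,jl}: for nef classes $a,b,h\in N^1(X)_\R$ and $0\leq\ell\leq n$,
\begin{equation}\label{rkt}
(a^n)(b^\ell\cdot h^{n-\ell})\leq\binom n\ell(b^\ell\cdot a^{n-\ell})(a^\ell\cdot h^{n-\ell}).
\end{equation}

\section{Preliminary remarks}\label{prelim}
In this section we show that every Gromov-Hausdorff limit is a measurable quotient of $X$, and we relate our approach to the literature. Here $\alpha_i\to\alpha$ is any sequence of K\"ahler classes. After passing to a subsequence we may assume that $\omega_i\to T\in\PP(\alpha)$ and $(X,\omega_i,\mu)\to(Y,d,m)$, with maps $F_i$ as above.

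\begin{prop}\label{quot}
Along a further subsequence, $F_i$ converges $\mu$-almost everywhere to a map $\pi:X\to Y$ with $\pi_*\mu=m$. If $f:Y\to\R$ is $1$-Lipschitz, then $f\circ\pi\in\LL(T)$.
\end{prop}
\begin{proof}
For a $1$-Lipschitz function $f$ on $Y$ put
\begin{equation}\label{lift}
f_i(x)=\inf_{x'\in X}\big(f(F_i(x'))+d_{\omega_i}(x,x')\big).
\end{equation}
Then $|f_i-f\circ F_i|\leq\ve_i$, and $Q(f_i)\leq\omega_i$ almost everywhere. Hence
$$\int_X|\nabla f_i|^2_{\omega_0}\,\omega_0^n\leq n\int_X\omega_i\wedge\omega_0^{n-1}\leq C.$$
By Rellich's theorem for the fixed metric $\omega_0$, a subsequence of $f_i$ converges almost everywhere. Apply this to $f=d(y,\cdot)$ for $y$ in a countable dense subset of $Y$, and take a diagonal subsequence. Then for almost every $x$ the numbers $d(y,F_i(x))$ converge for all these $y$. Since $Y$ is compact, $F_i(x)$ converges to a point $\pi(x)$. Dominated convergence gives $\pi_*\mu=m$.

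For any $1$-Lipschitz $f$ we now have $f_i\to f\circ\pi$ almost everywhere and weakly in $W^{1,2}(X,\omega_0)$. If $\Theta$ is a smooth positive $(n-1,n-1)$-form, the functional $u\mapsto\int_XQ(u)\wedge\Theta$ is weakly lower semicontinuous. So $\int_XQ(f\circ\pi)\wedge\Theta\leq\int_XT\wedge\Theta$.
\end{proof}

We will use the Arzel\`a-Ascoli theorem in the following form. If the functions $u_i$ are uniformly bounded and $(\Lambda+o(1))$-Lipschitz for $\omega_i$, then along a subsequence $u_i-f\circ F_i\to0$ uniformly, for some $\Lambda$-Lipschitz function $f$ on $Y$. In particular $u_i\to f\circ\pi$ almost everywhere.

Let us say that a compact metric measure space $(Y,d,m)$ of full support, together with a measurable map $\pi:X\to Y$, \emph{realizes} $T$ if $\pi_*\mu=m$ and \eqref{real} holds.

\begin{lem}\label{unique}
Two realizations of $T$ differ by a measure-preserving isometry that commutes almost everywhere with the maps from $X$.
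\end{lem}
\begin{proof}
Since $m$ has full support, $\pi^*:C(Y)\to L^\infty(\mu)$ is an isometric embedding of algebras. Its image is the closure of $\bigcup_{\Lambda>0}\Lambda\LL(T)$, which depends only on $T$. Two realizations therefore give an isomorphism $C(Y)\cong C(Y')$ compatible with the pullbacks to $X$. It is induced by a homeomorphism, and it preserves integrals and the set of $1$-Lipschitz functions.
\end{proof}

Functions whose gradient is bounded by a closed positive current were introduced by Dinh and Sibony \cite{ds} in complex dynamics. Vu \cite{vu} used the fact that distance functions of K\"ahler metrics are of this kind to prove diameter bounds. The proof of Proposition \ref{quot} starts from the same observation.

The main point of Theorem \ref{main1} is the converse of Proposition \ref{quot}, which gives a lower bound for distances. In \cite{rz,ct,stz} the limit is identified by using convergence of the metric tensors on a Zariski open set, and then controlling the geodesics that leave this set. In \cite{fo} the collapse of a $K3$ surface is analyzed through fibration theorems that rest on $\ve$-regularity in real dimension four. Neither tool is available for a general nef class. Indeed $T$ can be singular with respect to $\mu$, and we know no lower bound for its potential. We will instead truncate the potentials at a level close to zero, and test the resulting inequality against the heat kernel on $1$-forms.

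\section{Limits of Ricci-flat metrics}\label{limits}
In this section we prove Theorems \ref{main1} and \ref{main2}. If $\alpha_i$ dominates $\alpha$, we replace $\alpha_i$ by $\alpha_i/\lambda_i$, which changes none of the limits. We can then choose closed positive currents
$$N_i\in\alpha_i-\alpha.$$
Their masses tend to zero, so $N_i\to0$. Gradients, norms of tensors and heat flows are those of $\omega_i$. The key estimate is the following.

\begin{prop}\label{key}
Suppose that $\alpha_i$ dominates $\alpha$ and $\omega_i\to T$, and let $u\in\LL(T)$. Let $\xi_i$ be smooth vector fields with $\|\xi_i\|_{L^\infty}+\|\nabla\xi_i\|_{L^2}\leq C$. Then
$$\int_Xdu(\xi_i)\,d\mu\leq\int_X|\xi_i|\,d\mu+o(1).$$
\end{prop}
\begin{proof}
Write $T+N_i=\omega_i+\ddb w_i$ with $\int_Xw_i\,d\mu=0$. By Lemma \ref{pot}, $w_i\to0$ in $L^1$. Also
\begin{equation}\label{ineq1}
\omega_i+\ddb w_i\geq Q(u).
\end{equation}
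Choose $\delta_i\to0$ so slowly that the sets $G_i=\{w_i\geq-\delta_i\}$ satisfy $\mu(G_i)\to1$. Let $\chi_i$ be a smooth convex function on $\R$ that vanishes on $(-\infty,-2\delta_i]$ and has derivative $1$ on $[-\delta_i,\infty)$, and put $v_i=\chi_i(w_i)$. We claim that
\begin{equation}\label{ineq2}
\omega_i+\ddb v_i\geq\chi_i'(w_i)\,Q(u)\geq\mathbf{1}_{G_i}\,Q(u).
\end{equation}
For smooth $w$ and $\omega\geq0$ we have
$$\omega+\ddb\chi_i(w)=(1-\chi_i')\,\omega+\chi_i'\,(\omega+\ddb w)+\tfrac12\chi_i''\,Q(w)\geq\chi_i'(w)(\omega+\ddb w).$$
We mollify \eqref{ineq1} in a coordinate chart, apply this inequality, and pass to the limit. This is legitimate because $Q(u)$ has $L^1$ coefficients and $\chi_i'$ is bounded and continuous, and it proves \eqref{ineq2}. Since $0\leq v_i\leq2\delta_i+|w_i|$, inequality \eqref{psh} gives
\begin{equation}\label{small}
\|\nabla v_i\|^2_{L^2}\leq2n\,(2\delta_i+\|w_i\|_{L^1})\to0.
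\end{equation}

Fix $\eta>0$ and put
$$\rho_i=(|\xi_i|^2+\eta^2)^{1/2},\qquad A_i=\frac{\xi_i\otimes\xi_i+J\xi_i\otimes J\xi_i}{2\rho_i}.$$
Since $J$ is parallel, $|\nabla A_i|\leq C(n)|\nabla\xi_i|$. On a K\"ahler manifold,
$$\rho_i^{-1}(\ddb v_i)(\xi_i,J\xi_i)=\langle\nabla^2v_i,A_i\rangle$$
in the sense of distributions. We evaluate \eqref{ineq2} on $(\xi_i,J\xi_i)$, divide by $\rho_i$ and integrate. As $\mu$ is a multiple of the Riemannian measure of $\omega_i$, we may integrate by parts, and \eqref{small} gives
$$\int_{G_i}\frac{du(\xi_i)^2}{\rho_i}\,d\mu\leq\int_X\frac{|\xi_i|^2}{\rho_i}\,d\mu-\int_X\langle\nabla v_i,\mathrm{div}A_i\rangle\,d\mu\leq\int_X\rho_i\,d\mu+o(1).$$
Since $du(\xi_i)\leq\frac12\big(\rho_i^{-1}du(\xi_i)^2+\rho_i\big)$, it follows that
$$\int_{G_i}du(\xi_i)\,d\mu\leq\int_X\rho_i\,d\mu+o(1)\leq\int_X|\xi_i|\,d\mu+\eta+o(1).$$
On the complement of $G_i$ we use \eqref{energy}:
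$$\int_{X\backslash G_i}|du(\xi_i)|\,d\mu\leq C\|\nabla u\|_{L^2}\,\mu(X\backslash G_i)^{1/2}\leq C\sqrt n\,\mu(X\backslash G_i)^{1/2}\to0.$$
As $\eta$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Pass to a subsequence for which we have $(Y,d,m)$ and $\pi$ as in Proposition \ref{quot}. We show that they realize $T$. Let $u\in\LL(T)$, fix $s>0$, and let $P^i_s$ be the heat flow of $\omega_i$. Choose a unit vector $e_i$ that maximizes $d(P^i_su)$ on the unit tangent bundle of $\omega_i$, and let $\xi_i$ be the vector field that Lemma \ref{heat}(b) associates to it. By Proposition \ref{key},
$$\sup_X|\nabla P^i_su|=\int_Xdu(\xi_i)\,d\mu\leq1+o(1).$$
The functions $P^i_su$ have the same mean as $u$, so they are uniformly bounded. A subsequence therefore converges almost everywhere to $f_s\circ\pi$, where $f_s$ is $1$-Lipschitz on $Y$. By Lemma \ref{heat}(a) and \eqref{energy} we have $\|P^i_su-u\|^2_{L^2}\leq ns$, and so $\|f_s\circ\pi-u\|_{L^2}^2\leq ns$. Along a sequence $s\to0$ the $f_s$ converge uniformly to a $1$-Lipschitz function $f$, and $u=f\circ\pi$. Together with Proposition \ref{quot} this proves \eqref{real}.

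Along the subsequence, $d_{\omega_i}(x,x')\to d(\pi(x),\pi(x'))$ boundedly and almost everywhere on $X\times X$. By Lemma \ref{unique}, neither the limit space nor this limit function depends on the subsequence. So the whole sequence converges.
\end{proof}

We now come to Theorem \ref{main2}. The next proposition produces many currents in $\alpha$ from functions on the limit space. Auxiliary Monge-Amp\`ere equations have been used to bound diameters in \cite{gpss,vu}, and the Cauchy-Schwarz inequality below is the usual one for the Monge-Amp\`ere energy.

\begin{prop}\label{span}
Let $\alpha_i\to\alpha$ be any K\"ahler classes, and let $T$, $Y$ and $\pi$ be as in Proposition \ref{quot}. Then $\pi^*L^1(Y,m)\subset\HH_\alpha$. Equality holds if $\alpha_i$ dominates $\alpha$.
\end{prop}
\begin{proof}
Let $g\in L^\infty(\mu)$ annihilate $\HH_\alpha$, and let $f$ be $1$-Lipschitz on $Y$. By the Hahn-Banach theorem and the density of Lipschitz functions in $L^1(Y,m)$, the inclusion will follow once we show that $\int_X(f\circ\pi)\,g\,d\mu=0$.

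Constants belong to $\HH_\alpha$, so $g$ has mean zero. We may assume that $|g|\leq\frac14$. Choose smooth functions $g_i$ of mean zero with $|g_i|\leq\frac12$ and $g_i\to g$ almost everywhere. By Yau's theorem there are K\"ahler metrics
$$\omega_i'=\omega_i+\ddb\psi_i,\qquad(\omega_i')^n=(1+g_i)\,\omega_i^n,\qquad\int_X\psi_i\,d\mu=0.$$
Along a subsequence $\omega_i'$ converges to a current in $\PP(\alpha)$. By Lemma \ref{pot}, $\psi_i$ then converges in $L^1$ to some $\psi\in\HH_\alpha$, and so $\int_X\psi_ig_i\,d\mu\to\int_X\psi g\,d\mu=0$. The closed positive form
$$\Theta_i=\frac1{\alpha_i^n}\sum_{p=0}^{n-1}\omega_i^p\wedge(\omega_i')^{n-1-p}$$
satisfies $\ddb\psi_i\wedge\Theta_i=g_i\,\mu$ and $\int_X\omega_i\wedge\Theta_i=n$. Let $f_i$ be as in \eqref{lift}. Integration by parts and the Cauchy-Schwarz inequality give
\begin{equation*}\begin{split}
\left(\int_Xf_ig_i\,d\mu\right)^2&\leq\left(\int_X\sqrt{-1}\de f_i\wedge\db f_i\wedge\Theta_i\right)\left(\int_X\sqrt{-1}\de\psi_i\wedge\db\psi_i\wedge\Theta_i\right)\\
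&\leq-\frac n2\int_X\psi_ig_i\,d\mu\to0.
\end{split}\end{equation*}
Since $f_ig_i\to(f\circ\pi)\,g$ boundedly and almost everywhere, the inclusion follows.

Now suppose that $\alpha_i$ dominates $\alpha$, and let $T'=T+\ddb\psi\in\PP(\alpha)$, where $\psi$ has mean zero. Write $T'+N_i=\omega_i+\ddb\phi_i$ with $\phi_i$ of mean zero, so that $\phi_i\to\psi$ in $L^1$. Lemma \ref{heat}(a) gives $\|P^i_s\phi_i-\phi_i\|_{L^1}\leq4ns$. For fixed $s$, Lemma \ref{heat}(c) shows that a subsequence of $P^i_s\phi_i$ converges to $f_s\circ\pi$ with $f_s$ Lipschitz. Thus $\|\psi-f_s\circ\pi\|_{L^1}\leq4ns$ for all $s>0$, and $\psi$ lies in the closed subspace $\pi^*L^1(Y,m)$. These functions $\psi$ and the constants span a dense subspace of $\HH_\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
The class $\alpha$ is rigid exactly when $\HH_\alpha$ consists of the constants. Since $m$ has full support, $Y$ is a point exactly when $\pi^*L^1(Y,m)$ consists of the constants. So the inclusion in Proposition \ref{span}, applied to all subsequences, gives (i)$\Rightarrow$(ii), and the equality gives (iii)$\Rightarrow$(i). The implication (ii)$\Rightarrow$(iii) is clear.
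\end{proof}

\begin{prop}\label{dim}
In the setting of Theorem \ref{main1}, the dimension $k$ of $Y_T$ is at most $2\nu(\alpha)$.
\end{prop}
\begin{proof}
Suppose that $k>2\nu(\alpha)$, and put $q=\nu(\alpha)+1$. Take the functions $f_{a,i}$ from Theorem \ref{cc}(b). The $(1,0)$-parts of $k$ independent real covectors span a complex space of dimension at least $k/2$, hence at least $q$. By compactness, at a point where the Gram matrix lies between $\frac12\mathrm{Id}$ and $C\,\mathrm{Id}$, the wedge product of some $q$ of the $\de f_{a,i}$ has norm bounded below. After relabelling and passing to a subsequence, the $(q,0)$-forms
$$\Xi_i=\de f_{1,i}\wedge\dots\wedge\de f_{q,i}$$
therefore satisfy $\|\Xi_i\|_{L^2}^2\geq c>0$. Bochner's formula gives $\|\nabla^2f_{a,i}\|_{L^2}=\|\Delta f_{a,i}\|_{L^2}\leq C$, and so
\begin{equation}\label{xi}
\|\Xi_i\|_{L^\infty}+\|\de^*\Xi_i\|_{L^2}\leq C.
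\end{equation}
By Arzel\`a-Ascoli we may also assume that each $f_{a,i}$ converges almost everywhere as $i\to\infty$.

Since $\alpha_i-\alpha$ is pseudoeffective and both classes are nef, $\alpha^p\cdot\alpha_i^{n-p}\leq\alpha_i^n$ for all $p$. Also $\alpha^q=0$. So we can choose $j=j(i)\geq i$ with
\begin{equation}\label{j}
\alpha_j^p\cdot\alpha_i^{n-p}\leq2\alpha_i^n\quad(0\leq p\leq n),\qquad\alpha_j^q\cdot\alpha_i^{n-q}\leq\frac{\alpha_i^n}i.
\end{equation}
For Lipschitz functions $u_1,\dots,u_p$ we have
$$|\de u_1\wedge\dots\wedge\de u_p|^2\,\omega_i^n=c(n,p)\,Q(u_1)\wedge\dots\wedge Q(u_p)\wedge\omega_i^{n-p}.$$
Combined with \eqref{j}, this has two consequences:
\begin{equation}\label{w1}
\|\de u_1\wedge\dots\wedge\de u_p\|_{L^2}\leq C\quad\textrm{if all } Q(u_a)\leq C(\omega_i+\omega_j),
\end{equation}
\begin{equation}\label{w2}
\|\de f_{1,j}\wedge\dots\wedge\de f_{q,j}\|_{L^2}\to0.
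\end{equation}
The norms here are still those of $\omega_i$.

Fix $\eta>0$ and put
$$h_a=f_{a,i}+\max\big(-\eta,\min(\eta,f_{a,j}-f_{a,i})\big),\qquad\Xi_i'=\de h_1\wedge\dots\wedge\de h_q.$$
Almost everywhere $dh_a$ equals $df_{a,i}$ or $df_{a,j}$, so $Q(h_a)\leq C(\omega_i+\omega_j)$. Replacing one factor at a time, we can write
$$\Xi_i-\Xi_i'=\sum_{a=1}^q\de\big((f_{a,i}-h_a)\,\zeta_a\big),$$
where $\zeta_a$ is, up to sign, a wedge product of $q-1$ of the forms $\de f_{a',i}$ and $\de h_{a'}$. Since $|f_{a,i}-h_a|\leq\eta$, the bounds \eqref{xi} and \eqref{w1} give
$$\left|\int_X\langle\Xi_i-\Xi_i',\Xi_i\rangle\,d\mu\right|\leq C\eta,$$
with $C$ independent of $\eta$ and $i$. Let $E_i$ be the open set where $|f_{a,j}-f_{a,i}|<\eta$ for all $a$. Then $\mu(E_i)\to1$, and on $E_i$ the form $\Xi_i'$ is the one in \eqref{w2}. Using \eqref{w1} on the complement,
$$\left|\int_X\langle\Xi_i',\Xi_i\rangle\,d\mu\right|\leq o(1)+C\mu(X\backslash E_i)^{1/2}\to0.$$
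Hence $c\leq C\eta$ for every $\eta>0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Part (a) is Proposition \ref{span}. Let $k$ be the dimension of $Y_T$. Let $(Y',m')$, $\pi'$ and $T'$ come from any other sequence tending to $\alpha$, as in Proposition \ref{quot}, and let $k'$ be the dimension of $Y'$. We will show that $k'\leq k$. This gives (c). Applied in both directions to two dominating sequences, and combined with Proposition \ref{dim}, it also gives (b).

By Theorem \ref{cc}(a) there are a Lipschitz map $\Psi':Y'\to\R^{k'}$ and a Borel set $A\subset Y'$ with $m'(A)>0$ such that $\Psi'_*(m'|_A)$ is absolutely continuous. Each component $u$ of $\Psi'\circ\pi'$ is a bounded function in a multiple of $\LL(T')$. Since $T'\in\PP(\alpha)$, inequality \eqref{energy} bounds the energy of $u$ with respect to the metrics $\omega_i$ of the dominating sequence. By Lemma \ref{heat}(d), $u$ agrees outside a set of measure $C\Lambda^{-2}$ with a function $u_i$ that is $\Lambda$-Lipschitz for $\omega_i$, and we may take $|u_i|\leq\sup|u|$. A subsequence of $u_i$ converges almost everywhere to $f\circ\pi$ with $f$ Lipschitz. The set where $u=u_i$ for infinitely many $i$ in this subsequence has measure at least $1-C\Lambda^{-2}$, and there $u=f\circ\pi$ almost everywhere.

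Taking $\Lambda$ large, we get a Lipschitz map $\Psi:Y_T\to\R^{k'}$ with $\Psi'\circ\pi'=\Psi\circ\pi$ on a subset of $(\pi')^{-1}(A)$ of positive measure. If $k<k'$, Theorem \ref{cc}(a) shows that $\Psi_*m$ is concentrated on a Lebesgue null set. This contradicts the absolute continuity of $\Psi'_*(m'|_A)$.
\end{proof}

\section{The projective case}\label{proj}
In this section $X$ is projective and we prove Theorem \ref{main3}. We first treat sequences that approach a semiample class from inside a polyhedral cone. The fibers may now collapse at several different rates, so the estimates of \cite{to10} for a segment do not apply. We use an energy argument instead.

\begin{prop}\label{semi}
Let $c$ be a semiample class, with contraction $\Phi:X\to B$. Let $\sigma_i$ be smooth closed forms with $0\leq\sigma_i\leq\ve_i\omega_0$, where $0<\ve_i\to0$, such that $c_i=c+[\sigma_i]$ lies in the ample cone. Write
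$$\CY(c_i)=T_c+\sigma_i+\ddb u_i,\qquad\int_Xu_i\,d\mu=0.$$
Then $u_i\to0$ in $L^1$, and $(X,\CY(c_i))$ converges in the Gromov-Hausdorff sense to the metric completion of $(B^\circ,\omega_c)$.
\end{prop}
\begin{proof}
Put $\omega_i=\CY(c_i)$ and $\ell=\dim B$. The functions $u_i+\Phi^*\varphi_c$ are plurisubharmonic with respect to $\Phi^*\omega_B+\ve_i\omega_0$ and have fixed mean. So $u_i\leq C$, and it is enough to consider a subsequence along which $u_i\to u$ in $L^1$. The function $u+\Phi^*\varphi_c$ is $\Phi^*\omega_B$-plurisubharmonic. Hence $u$ takes a constant value $\bar u(y)$ on the fiber $X_y$ for each $y\in B^\circ$, and by Hartogs' lemma
\begin{equation}\label{hartogs}
\limsup_{i\to\infty}\,\max_{X_y}u_i\leq\bar u(y).
\end{equation}

The current $S_i=T_c+\sigma_i$ has bounded potentials, so we can integrate by parts as in \cite{bt}. Since $\int_Xu_i\,\omega_i^n=0$ and $T_c^{\ell+1}=0$, we obtain
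\begin{equation}\label{en}\begin{split}
\int_X\sqrt{-1}\de u_i\wedge\db u_i\wedge\omega_i^{n-1}&\leq\int_Xu_i\,(S_i^n-\omega_i^n)\\
&=\sum_{p=0}^\ell\binom np\int_Xu_i\,T_c^p\wedge\sigma_i^{n-p}.
\end{split}\end{equation}
Apply \eqref{rkt} with $a=[\sigma_i]+\ve_ic$, $b=c$ and $h=[\omega_0]$. Since $c^{\ell+1}=0$, $c^\ell\cdot h^{n-\ell}>0$ and $a^\ell\cdot h^{n-\ell}\leq C\ve_i^\ell$, this gives
$$\ve_i^p\,c^p\cdot[\sigma_i]^{n-p}\leq a^n\leq C\ve_i^\ell\,c^\ell\cdot[\sigma_i]^{n-\ell}\leq C\ve_i^\ell\,c_i^n.$$
As $u_i\leq C$, the terms with $p<\ell$ in \eqref{en} are at most $C\ve_i\,c_i^n$. The measure $\binom n\ell T_c^\ell\wedge\sigma_i^{n-\ell}$ does not charge proper analytic sets, and the integral of $\sigma_i^{n-\ell}$ over $X_y$ does not depend on $y\in B^\circ$. So this measure pushes forward to $t_i\,c_i^n\,\Phi_*\mu$ for some number $t_i\in[0,1]$. Therefore
$$\frac1{2n}\int_X|\nabla u_i|^2\,d\mu\leq C\ve_i+t_i\int_{B^\circ}\max_{X_y}u_i\;d\Phi_*\mu(y).$$
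By \eqref{hartogs} and Fatou's lemma, the upper limit of the last integral is at most $\int_Xu\,d\mu=0$. The uniform Poincar\'e inequality now gives $u_i\to0$ in $L^2$.

Thus $\omega_i\to T_c$, and by Theorem \ref{main1} the spaces converge to $Y_{T_c}$. To identify this space we compute $\LL(T_c)$. If $w\in\LL(T_c)$, then $w$ is locally Lipschitz on $\Phi^{-1}(B^\circ)$ and $dw$ vanishes along the fibers. So $w=v\circ\Phi$, where $v$ is $1$-Lipschitz for the length distance $d_c$ of $(B^\circ,\omega_c)$. Conversely, let $v$ be bounded and $1$-Lipschitz for $d_c$. Then $Q(v\circ\Phi)\leq T_c$ outside a proper analytic set. Such a set has zero $W^{1,2}$-capacity, so $v\circ\Phi\in\LL(T_c)$. By \eqref{real} the oscillation of $v$ is then at most $\diam\,Y_{T_c}$, and truncation shows that the boundedness assumption is automatic.

In particular $y\mapsto d_c(y,\Phi(\cdot))$ embeds $B^\circ$ isometrically in a bounded subset of $\LL(T_c)\subset L^\infty(\mu)$. Such a subset is precompact, by \eqref{real} and Arzel\`a-Ascoli. So the completion of $B^\circ$ is compact. With the measure $\Phi_*\mu$ and the map $\Phi$ it realizes $T_c$, and by Lemma \ref{unique} it is $Y_{T_c}$.
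\end{proof}

Filip and Tosatti \cite{ft23} used automorphisms to study boundary currents and collapse on certain $K3$ surfaces. In the proof below the only property of the automorphisms that enters the estimates is that they preserve $\mu$.

\begin{proof}[Proof of Theorem \ref{main3}]
We may assume that no $L_j$ is numerically trivial. Choose smooth semipositive forms $\theta_j\in c_1(L_j)$. Let $\alpha_i$ be a sequence in the ample cone that dominates $\alpha$, normalized so that there are closed positive currents $N_i\in\alpha_i-\alpha$. By (H),
$$\alpha_i=\gamma_i^*c_i,\qquad c_i=\sum_ja_{ij}L_j,\quad a_{ij}\geq0.$$

Measure degrees with respect to a fixed ample line bundle. Each $\gamma_i^*L_j$ has degree at least $1$, and $\alpha_i$ has bounded degree. So along a subsequence $a_{ij}\to a_j$. Put $c=\sum_ja_jL_j$. If $a_j>0$, the integral nef classes $\gamma_i^*L_j$ have bounded degree, so they range over a finite set. After passing to a further subsequence, the semiample class
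$$b=\gamma_i^*c$$
does not depend on $i$. Then $\gamma_i^*T_c=T_b$ for all $i$.

Choose $\tau_i\to1$ with $a_{ij}\geq\tau_ia_j$ for all $j$, and put $\sigma_i=\sum_j(a_{ij}-\tau_ia_j)\theta_j$. Proposition \ref{semi}, applied to $c_i/\tau_i$, gives
$$\CY(c_i)=\tau_iT_c+\sigma_i+\ddb u_i,\qquad u_i\to0\textrm{ in }L^1,$$
with $u_i$ of mean zero. Pulling back by $\gamma_i$,
\begin{equation}\label{split}
\omega_i=\tau_iT_b+\gamma_i^*\sigma_i+\ddb(u_i\circ\gamma_i).
\end{equation}
Since $\gamma_i$ preserves $\mu$, also $u_i\circ\gamma_i\to0$ in $L^1$. The forms $\gamma_i^*\sigma_i$ are semipositive and their classes tend to $\alpha-b$. So $\alpha-b$ is nef, and along a subsequence $\gamma_i^*\sigma_i\to R\in\PP(\alpha-b)$. Thus $\omega_i\to T:=R+T_b$. Moreover $(X,\omega_i)$ is isometric to $(X,\CY(c_i))$, which converges to the completion attached to $c$. That space is isometric to the completion attached to $b$.

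We claim that
\begin{equation}\label{fixed}
\PP(\alpha)=R+\PP(b).
\end{equation}
One inclusion is clear. For the other, let $T'=T+\ddb\psi\in\PP(\alpha)$ with $\psi$ of mean zero. Write $T'+N_i=\omega_i+\ddb\psi_i$ with $\psi_i$ of mean zero, so that $\psi_i\to\psi$ in $L^1$. Put $w_i=\psi_i\circ\gamma_i^{-1}+u_i$. By \eqref{split},
$$\tau_iT_c+\sigma_i+\ddb w_i=(\gamma_i)_*(T'+N_i)\geq0.$$
These currents lie in the classes $c_i$, so they have bounded mass. By Lemma \ref{pot}, a subsequence of $w_i$ converges in $L^1$ to a function $w$ with $T_c+\ddb w\geq0$. Then $T_b+\ddb(w\circ\gamma_i)\geq0$ for all $i$, and
$$\|w\circ\gamma_i-\psi\|_{L^1}\leq\|w-w_i\|_{L^1}+\|u_i\|_{L^1}+\|\psi_i-\psi\|_{L^1}\to0.$$
Hence $T'-R=T_b+\ddb\psi\geq0$, and \eqref{fixed} is proved.

Next suppose that $b'$ is semiample and that $R'$ is a closed positive current in $\alpha-b'$. For any point $x\in X$ there is an effective $\R$-divisor $D$ in the class $b'$ that avoids $x$. By \eqref{fixed} we have $R'+[D]\geq R$, so $R'\geq R$ near $x$. Therefore
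\begin{equation}\label{min}
R'\geq R\quad\textrm{on }X.
\end{equation}
With $b'=b$ this shows that $\alpha-b$ is rigid, because $R'$ and $R$ then have the same mass. If also $\PP(\alpha)=R'+\PP(b')$, then \eqref{min} holds in both directions, so $R'=R$ and $b'=b$. Finally $(\gamma_i)_*(\alpha-b)$ is nef, and
$$(c_i-c)-(\gamma_i)_*(\alpha-b)=(\gamma_i)_*(\alpha_i-\alpha)$$
is pseudoeffective. So the degree of $(\gamma_i)_*(\alpha-b)$ tends to zero, and hence so does the class. This proves (a). Since $R$ and $b$ do not depend on the sequence or on the subsequences we chose, (b) follows.

For (c) we may assume, after applying automorphisms, that the classes are $s_ic_i$, where $s_i>0$ and $c_i=\sum_ja_{ij}L_j$ with $\sum_ja_{ij}=1$. Along a subsequence the $a_{ij}$ converge and $c_i\to c\neq0$. As above, $(X,\CY(c_i))$ converges to the completion attached to $c$, which has finite positive diameter. So $s_i$ converges to some $s\in(0,\infty)$, and the limit space is the completion attached to $sc$.
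\end{proof}

\section{Examples}\label{examples}
We start with tori, where everything can be computed. A nef class on a torus $X$ contains a translation invariant semipositive form $T$, and the flat metrics converge to $T$ smoothly. Let $H$ be the closure of the subgroup generated by the kernel of $T$. The functions in $\LL(T)$ are $H$-invariant, and $Y_T$ is the real torus $X/H$ with the quotient metric. Its dimension can be odd.

Tori also show that Theorem \ref{main1} fails without the domination hypothesis. On the square of an elliptic curve $E$, with coordinates $z,w$, consider
$$\omega_t=\sqrt{-1}\big(t^2\,dz\wedge d\bar z+(dz+t\,dw)\wedge(d\bar z+t\,d\bar w)\big),\qquad t\to0.$$
These flat metrics converge smoothly to $T=\sqrt{-1}dz\wedge d\bar z$, and $Y_T=E$. But every point has a lift $(z,w)$ with $|z|\leq C$ and $|w+z/t|\leq C$. So the diameter of $\omega_t$ is $O(t)$, and the Gromov-Hausdorff limit is a point.

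Next we consider rigid classes. Sibony, Soldatenkov and Verbitsky \cite{ssv} proved that on an irreducible hyperk\"ahler manifold with $b_2\geq7$, a nef isotropic class that is orthogonal to no nonzero rational class is rigid. By Corollary \ref{rigid}, the Ricci-flat metrics collapse to a point along every sequence that tends to such a class. The same holds on any Calabi-Yau manifold for a nef class $\alpha$ whose $\Aut(X)$-orbit has $0$ in its closure. Indeed the $L^1$-diameter of the set of normalized potentials of $\PP(\alpha)$ is invariant under automorphisms, and it tends to zero with the class. So $\alpha$ is rigid.

Condition (H) holds for abelian varieties \cite{ps}, for projective $K3$ surfaces \cite{sterk}, and for general Schoen threefolds \cite{gm}. It holds for projective irreducible hyperk\"ahler manifolds with $b_2\geq6$, by the cone theorem of Amerik-Verbitsky \cite{av} and the recent semiampleness theorem of Engel-Mauri \cite{em}. Numerical semiampleness of nef line bundles on all Calabi-Yau manifolds has been announced in \cite{oai}. Granting that result, (H) follows from the cone conjecture alone.

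Suppose that (H) holds and that $\alpha$ spans an irrational extremal ray of the nef cone. Then $b$ and each of its rational summands are proportional to $\alpha$, so $b=0$. Hence $\alpha$ is rigid and the metrics collapse to a point. This is the behaviour predicted for $K3$ surfaces in \cite[Conjecture 3.25]{to20}, which can fail outside $N^1(X)_\R$ by \cite{fo}.

Finally, (H) holds trivially if the nef cone is spanned by finitely many semiample classes. This is the case for smooth anticanonical hypersurfaces of dimension at least three in products of projective spaces. Then Proposition \ref{semi} applies, after rescaling and passing to subsequences, to every convergent sequence in the ample cone. So the map $\CY$ extends continuously to the whole nef cone in $N^1(X)_\R$, both for the weak topology and for the Gromov-Hausdorff topology. For such manifolds with $h^{2,0}=0$ this answers \cite[Question 1.3]{to25} positively. For a segment that ends at a rational semiample class we recover the theorem of Song-Tian-Zhang \cite{stz}. In that case the limit is homeomorphic to $B$, by Sz\'ekelyhidi \cite{sz}.

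\section{Further directions}\label{direc}
The main problem left open is to remove (H), that is, to show that $T$ is the same for all sequences that dominate a given nef class. By Theorem \ref{main1} this would settle Gromov-Hausdorff convergence as well. Theorem \ref{main2} identifies any two limits as measure spaces and shows that they have the same dimension. We do not know whether the identification is always induced by a homeomorphism.

A second question is when the quotient $\pi$ is algebraic. Under (H), and for $\alpha\in N^1(X)_\R$, it is the contraction of $b$, and $k(\alpha)=2\dim B$. So the cone and abundance conjectures predict that $k(\alpha)$ is even for all such classes, and that a non-rigid nef class in $N^1(X)_\R$ is the sum of a nonzero semiample class and a nef class. The second prediction is a form of abundance for real classes, and it may be more accessible than the cone conjecture. The restriction to $N^1(X)_\R$ is necessary, as tori and the Kummer example of \cite{fo} show.

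It would also be interesting to understand the regularity of $Y_T$ for transcendental classes. In the examples above it is a smooth Riemannian manifold outside a closed set of measure zero. Our arguments do not show this in general.

\end{document}
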